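# Labelled Well Quasi Ordered Classes of Finite Relational Structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a class of finite structures over a finite relational signature that is well-quasi-ordered by embeddings with two labels stays well-quasi-ordered with labels from any well-quasi-order. This settles Pouzet's conjecture in every arity, without assuming that the class is hereditary or has bounded width. Such classes have tree decompositions of bounded width, and their members can be linearly ordered without losing the property. The property is decidable for images of MSO-interpretations of trees. As a byproduct, a homogeneous structure over a finite relational signature has a well-quasi-ordered age exactly when it is monadically NIP.

## 1 Introduction

The theorems of Higman on words [7], of Kruskal on trees [9], and of Robertson and Seymour on graph minors [16] are the main sources of well-quasi-orders in combinatorics. The first two are used above all as constructions: given a well-quasi-order of labels, they produce a well-quasi-order of labelled objects.

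For the embedding relation between finite structures, labels make a difference. Finite paths form a chain under induced subgraphs, but they form an antichain once their endpoints are coloured. In 1972, Pouzet asked whether two colours always suffice to reveal such a failure [12]. The current forms of this question and of a companion one are as follows.

**Conjecture 1** (Pouzet [12], [14, Problems 9]). *If a hereditary class of finite relational structures is well-quasi-ordered with two labels, then it is well-quasi-ordered with labels from any well-quasi-order.*

**Conjecture 2** (Pouzet [14, Problems 12]). *If a class is well-quasi-ordered with labels from any well-quasi-order, then its members can be linearly ordered so that the class of ordered structures has the same property.*

Recent progress has concerned graphs. Daligault, Rao and Thomassé [3] treated classes generated by relabel functions. Lopez [10] showed that, for the image of an MSO-interpretation of words, a computable number of labels is enough and the property is decidable. Dumas and Lopez [4] lowered this number to two and passed from words to trees, obtaining both conjectures for hereditary graph classes of bounded clique-width. Duron, Mählmann and Toruńczyk [5] then proved that every hereditary graph class that is well-quasi-ordered with two labels has bounded clique-width. Together, [4] and [5] settle the conjectures for hereditary classes of graphs.

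Two restrictions remain. The proof in [5] rests on the forbidden induced subgraphs of monadically dependent graph classes, so it does not cover relations of higher arity. It also needs heredity, and its authors leave open whether this assumption can be dropped, even for graphs.

**Contributions.** We remove both restrictions. Theorem 20 states that *every* class of finite structures over a finite relational signature that is well-quasi-ordered with two labels is well-quasi-ordered with arbitrary well-quasi-ordered labels, even after taking its hereditary closure and adding suitable linear orders. By the example of paths, the number two is optimal. Theorem 23 extends the decision procedures of [10, 4] to all arities. Theorem 25 proves, for finite signatures, a conjecture of Braunfeld and Laskowski [2] that extends a question of Macpherson.

The two labels are used only once, to obtain infinite structures whose finite subsets are well-quasi-ordered by elementary maps. We then show that indiscernible sequences in these structures give cuts of finite rank, and we assemble the cuts into linked tree decompositions.

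We do not use the theorems of [10, 4, 5], but several ideas come from earlier work. Passing from a labelled well-quasi-order to an ω-categorical structure goes back to Pouzet [13]. The route through monadic dependence and low-rank separators is that of [5], and decomposing a model along a sequence is due to Shelah [17] and to Braunfeld and Laskowski [2]. As in [10], we exploit the gap that a short structure leaves when it is embedded in a much longer one. The last step adapts the linked decompositions of Thomas [19] and of Geelen, Gerards and Whittle [6].

**Outline.** Section 2 introduces labels, ranks and indiscernible sequences. Section 3 proves the main theorem. Section 4 treats MSO-interpretations and homogeneous structures. The lemmas are proved in the appendices.

## 2 Preliminaries

We fix a finite relational signature $\sigma$ and an integer $k\ge2$ bounding its arities. Substructures are induced, and embeddings are isomorphisms onto substructures. Classes consist of finite $\sigma$-structures, and ${\downarrow}\mathcal C$ is the class of structures that embed in a member of $\mathcal C$.

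A quasi-order is a *well-quasi-order* (wqo) if every infinite sequence contains $x_i\le x_j$ with $i<j$. Every infinite sequence then has an infinite increasing subsequence. For a quasi-order $\Lambda$, let $\mathsf{Label}_\Lambda(\mathcal C)$ consist of the members of $\mathcal C$ with a map $\mathsf l$ from their elements to $\Lambda$. It is ordered by the embeddings $f$ such that $\mathsf l(x)\le \mathsf l(f(x))$ for all $x$. The class $\mathcal C$ is

- *$n$-wqo* if $\mathsf{Label}_\Lambda(\mathcal C)$ is wqo when $\Lambda$ is an antichain of size $n$;
- *$\infty$-wqo* if it is $n$-wqo for all $n$;
- *labelled-wqo* if $\mathsf{Label}_\Lambda(\mathcal C)$ is wqo for every wqo $\Lambda$;
- *orderably labelled-wqo* if one can add a linear order to each member so that the resulting class is labelled-wqo.

**Example 3.** Paths are $1$-wqo but not $2$-wqo. A class with finitely many isomorphism types is orderably labelled-wqo, since finite products of wqos are wqos. Being orderably labelled-wqo is preserved by subclasses and finite unions.

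### 2.1 Representing Classes of Structures

Write $\mathrm{qf}(\bar u)$ for the quantifier-free type of a tuple. A tuple is *short* if its length lies between $1$ and $k-1$.

**Definition 4.** Let $S,T$ be disjoint subsets of a structure $A$, possibly infinite. Two short tuples $\bar u,\bar u'$ of $S$, of the same length $j$, are *equivalent over $T$* if $\mathrm{qf}(\bar u\bar w)=\mathrm{qf}(\bar u'\bar w)$ for all $\bar w\in T^{k-j}$.

The *rank* $\rho(S,T)$ is the number of classes of short tuples of $S$ over $T$, plus the number of classes of short tuples of $T$ over $S$. It is $0$ if $S$ or $T$ is empty. We put $\rho(X)=\rho(X,A\setminus X)$.

A subset $S_0\subseteq S$ *represents $S$ over $T$* if every short tuple of $S$ is equivalent over $T$ to a tuple of $S_0$.

We often use the following substitution rule. In a $k$-tuple, replacing a subtuple by one that is equivalent over a set containing all the other entries does not change the quantifier-free type. Empty subtuples are left as they are.

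**Lemma 5** (Representatives). *Let $\emptyset\ne S\subseteq S'$ and $\emptyset\neq T\subseteq T'$, with $S'$ and $T'$ disjoint.*

1. *We have $\rho(S,T)\le\rho(S',T')$. Equality holds if $S$ represents $S'$ over $T'$ and $T$ represents $T'$ over $S'$. When $\rho(S',T')$ is finite, it holds only in this case.*
2. *If $T$ represents $T'$ over $S'$, then equivalence over $T$ and over $T'$ coincide on tuples of $S'$.*
3. *If $\rho(S',T')\le r$, then a set of size at most $kr$ represents $S'$ over $T'$. Conversely, if a set of size $m$ does so, then $\rho(S',T')$ is bounded in terms of $m$ and $\sigma$.*

**Definition 6.** A *decomposition* of a finite structure $A$ is a finite rooted tree with a set $X_t\subseteq A$ at each node $t$. The root carries $A$, and each leaf carries at most one element. Each other node has a left and a right child, whose sets partition its own. The *rank* of $t$ is $\rho(X_t)$, and the *width* of the decomposition is the largest rank of a node. The *width* of $A$ is the least width of a decomposition.

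This is a variant of Blumensath's partition width [1]. For graphs, bounded width means bounded rank-width, and hence bounded clique-width [11].

### 2.2 Indiscernible Sequences

We use basic model theory, as in [18]. A *limit structure* is an infinite $\sigma$-structure $\mathfrak M$ that has finitely many complete $n$-types for each $n$, and is $\kappa$-saturated and strongly $\kappa$-homogeneous for some $\kappa>2^{\aleph_0}$. We write $\mathrm{tp}$ for complete first-order types, and call a map *elementary* if it preserves them. The *age* of $\mathfrak M$ is the class of finite structures that embed in it. Unions of parameter sets are written by juxtaposition.

A sequence $I=(a_t)$ of finite tuples is *indiscernible over $B$* if all its increasing subsequences of any given finite length have the same type over $B$. Otherwise $B$ *breaks* $I$. Infinite indiscernible sequences are indexed by an order isomorphic to $\mathbb R$, and $I_{>u}$ denotes $(a_t)_{t>u}$. We use two standard facts, valid when $|B|\le2^{\aleph_0}$.

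- *Extraction.* Given arbitrarily long sequences of tuples of a fixed length, there is a sequence $I$ indiscernible over $B$ with the following property: every formula over $B$ that holds of increasing tuples of $I$ holds of some increasing tuple of one of the given sequences. In particular, every finite part of $I$ has the type over $\emptyset$ of such a tuple.
- *Sliding.* If $I$ is indiscernible over $B$, every automorphism of its index order is induced by an automorphism of $\mathfrak M$ that fixes $B$ pointwise.

## 3 Limit Structures and Linked Decompositions

### 3.1 From Two Labels to Limit Structures

A colouring with two labels can mark a finite set inside a member of the class. The unmarked elements can then serve as witnesses for the type of that set. This is why we will not need heredity.

**Definition 7.** A limit structure is *Noetherian* if, for every sequence $X_1,X_2,\dots$ of finite subsets, there are $i<j$ and an elementary map $X_i\to X_j$.

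**Lemma 8** (Limit Structures). *If $\mathcal C$ is $2$-wqo, then ${\downarrow}\mathcal C$ is the union of finitely many isomorphism types and finitely many ages of Noetherian limit structures.*

### 3.2 Breaking Indiscernible Sequences

An element that breaks two independent sequences gives rise to a grid. From this grid we build two large squares joined by a long strip. No colours are available to mark the squares, so we use their high connectivity to force an embedding to fix parts of them.

**Lemma 9** (Two Sequences). *Let $\mathfrak M$ be Noetherian and let $B,D$ be finite. Suppose that $I$ is indiscernible over $BJ$ and that $J$ is indiscernible over $BDI$. Then, for every element $c$, either $I$ is indiscernible over $BJc$ or $J$ is indiscernible over $BDIc$.*

**Lemma 10** (Triviality). *In a Noetherian limit structure, a set breaks an indiscernible sequence only if one of its elements does.*

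**Lemma 11** (Bounded Witnesses). *For every indiscernible sequence $I$ in a Noetherian limit structure, there is $n$ such that every element that breaks $I$ breaks a subsequence of length $n$.*

The rest of the argument uses only the following consequences of these lemmas.

**Definition 12.** A limit structure is *tame* if its infinite indiscernible sequences satisfy:

- **(T1)** if each of $I,J$ is indiscernible over the other, then no element breaks both;
- **(T2)** a set breaks $I$ only if one of its elements does;
- **(T3)** for each $I$ there is $n$ such that every element that breaks $I$ breaks a subsequence of length $n$.

Conditions (T1) and (T2) are known as dp-minimality [18] and endless indiscernible triviality [2].

### 3.3 Cuts of Finite Rank

We now cut a tame structure by separating the elements that break $I_{>u}$ from those that do not. An entry of $a_t$ is *constant* if it does not depend on $t$.

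**Lemma 13** (Chains of Cuts). *Let $\mathfrak M$ be tame, let $I=(a_t)_{t\in\mathbb R}$ be indiscernible, and let $E$ be a set of constant entries of $I$. There are an integer $r$ and partitions $(Y_u,Z_u)_{u\in\mathbb R}$ of $\mathfrak M$, with $Y_u$ increasing in $u$, such that:*

1. *$Y_u$ contains the entries of $a_t$ outside $E$, for all $t\le u$;*
2. *$Z_u$ contains $E$ and the non-constant entries of $a_t$, for all $t>u$;*
3. *$\rho(Y_u,Z_v)=r$ whenever $u\le v$.*

**Lemma 14** (Bounded Width). *The age of a tame limit structure has bounded width.*

Bounded width is not sufficient, as paths show. In a path, every separation of two distant parts cuts an edge, although the parts themselves are not adjacent. The next definition isolates this defect. It plays the role of the bad forest paths of [10].

**Definition 15.** Let $S,T$ be non-empty disjoint subsets of a finite structure $A$. A set $Y$ is *tight for $(S,T)$* if $S\subseteq Y\subseteq A\setminus T$ and $\rho(Y)=\rho(S,T)$. An *$r$-chain* is a sequence $\emptyset\ne X_1\subseteq\dots\subseteq X_n\subsetneq A$ of sets of rank at most $r$. It is *bad* if no pair $(X_i,A\setminus X_j)$ with $i<j$ has a tight set.

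**Lemma 16** (Bad Chains Are Short). *For every $r$, the bad $r$-chains in the age of a tame limit structure have bounded length.*

### 3.4 Ordering Decompositions

The theorem of [6] on linked decompositions assumes a submodular rank function. We do not need submodularity, because tight sets can be uncrossed directly.

**Lemma 17** (Linked Decompositions). *A non-empty finite structure $A$ of width at most $r$ has a decomposition of width at most $r$, with all $X_t$ non-empty, that satisfies the following. If $t'$ is a non-root ancestor of $t$ and $(X_t,A\setminus X_{t'})$ has a tight set, then some node on the path from $t'$ to $t$, ends included, has rank $\rho(X_t,A\setminus X_{t'})$.*

We combine this with the lemma on trees of Robertson and Seymour [15], in the form given in [6]. We identify each node with the edge above it.

**Theorem 18** ([15, 6]). *Consider an infinite disjoint union of finite rooted trees in which every non-leaf node has a left and a right child. Let $\lambda$ map the nodes to a finite linear order, and let $\preceq$ be a quasi-order on the nodes with no infinite strictly decreasing sequence. Assume that $t\preceq t'$ whenever $t'$ is an ancestor of $t$ and $\lambda(t)=\lambda(t')\le\lambda(u)$ for all $u$ between them.*

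*If the leaves are wqo and the roots are not, then there is an infinite antichain $t_0,t_1,\dots$ of non-leaf nodes whose left children form a $\preceq$-increasing sequence, and whose right children do too.*

**Lemma 19** (Ordering Classes of Bounded Width). *Let $\mathcal D$ be a class of width at most $r$ whose bad $r$-chains have bounded length. Then $\mathcal D$ is orderably labelled-wqo, and it has $2^{O(n)}$ members of size $n$ up to isomorphism.*

**Theorem 20** (Main Result). *Let $\mathcal C$ be any class of finite structures over a finite relational signature. The following are equivalent:*

1. *$\mathcal C$ is $2$-wqo;*
2. *$\mathcal C$ is $\infty$-wqo;*
3. *$\mathcal C$ is labelled-wqo;*
4. *${\downarrow}\mathcal C$ is orderably labelled-wqo.*

*When they hold, ${\downarrow}\mathcal C$ has bounded width and has $2^{O(n)}$ members of size $n$ up to isomorphism.*

*Proof.* The implications $4\Rightarrow3\Rightarrow2\Rightarrow1$ are immediate. Assume that $\mathcal C$ is $2$-wqo. By Lemma 8 and Example 3, it suffices to treat the age of one Noetherian limit structure. That structure is tame by Lemmas 9, 10 and 11. By Lemma 14, its age has width at most some $r$. By Lemma 16, the bad $r$-chains in this age have bounded length. Lemma 19 concludes. ∎

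**Corollary 21** (Pouzet's Conjectures). *Conjectures 1 and 2 hold over every finite relational signature, without heredity. Moreover, every $2$-wqo class of graphs, hereditary or not, has bounded clique-width.*

## 4 Interpretations and Homogeneous Structures

### 4.1 Deciding Labelled Well-Quasi-Ordering

An *MSO-interpretation* of finite labelled binary trees consists of a sentence that selects the input trees, a formula that selects the nodes forming the domain, and one formula for each relation of $\sigma$. Interpretations of words are a special case.

An *$r$-obstruction* in ${\downarrow}\mathcal C$ is a triple $(A,S,T)$ where $A\in{\downarrow}\mathcal C$, the sets $S,T\subseteq A$ are disjoint, non-empty and of size at most $kr$, and $(S,T)$ has no tight set in $A$. It is *minimal* if no proper substructure of $A$ containing $S\cup T$ gives an obstruction.

**Lemma 22** (Finitely Many Obstructions). *If ${\downarrow}\mathcal C$ has width at most $r$, then $\mathcal C$ is labelled-wqo if and only if the minimal $r$-obstructions in ${\downarrow}\mathcal C$ have bounded size.*

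**Theorem 23** (Decidability). *Given an MSO-interpretation of finite trees in a finite relational signature, one can decide whether its image $\mathcal C$ satisfies the conditions of Theorem 20.*

*Proof.* Let $X$ be the set of domain elements in a subtree of an input tree. The class of a short tuple of $X$ over the other elements is determined by the states that tree automata for the atomic relations reach at the root of the subtree. Hence $\rho(X)$ is bounded. It stays bounded after removing that root from $X$, by Lemma 5(3). These sets and the singletons form a decomposition.

The statement that these sets all have rank at most $r$ is expressible in MSO, which is decidable on finite trees. So we can search for such an $r$. Restricting decompositions to substructures shows that ${\downarrow}\mathcal C$ has width at most $r$.

By Lemma 5(1), tightness is expressible in MSO. Therefore the trees with a marked set of nodes that carries a minimal $r$-obstruction form an effectively regular language. By Parikh's theorem, one can decide whether the number of marked nodes is bounded. Apply Lemma 22. ∎

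### 4.2 Relationship with Monadic NIP

A countable structure is *homogeneous* if every isomorphism between finite substructures extends to an automorphism. Over a finite relational signature, it then has quantifier elimination. A theory is *monadically NIP* if no expansion of its models by unary predicates has the independence property.

**Theorem 24** ([2, Theorems 1.1 and 1.2, corrected version]). *A complete theory with infinite models is monadically NIP if and only if it is dp-minimal and has endless indiscernible triviality. If it has quantifier elimination in a relational language and is not monadically NIP, then the number of $n$-element structures in its age is asymptotically greater than $(n/d)!$ for some $d$.*

Braunfeld and Laskowski conjectured that the first three conditions below are equivalent for all ω-categorical homogeneous relational structures [2, Conjecture 1]. We obtain the case of finite signatures.

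**Theorem 25** (Homogeneous Structures). *For a countably infinite homogeneous structure $M$ over a finite relational signature, the following are equivalent:*

1. *$M$ is monadically NIP;*
2. *the age of $M$ has $2^{O(n)}$ members of size $n$ up to isomorphism;*
3. *the age of $M$ is wqo;*
4. *the age of $M$ is labelled-wqo.*

*Proof.* Let $\mathfrak M$ be a limit structure that is an elementary extension of $M$. If 3 holds, then $\mathfrak M$ is Noetherian by quantifier elimination, and so it is tame. If 1 holds, then Theorem 24 gives (T1) and (T2). Quantifier elimination gives (T3), because an atomic formula involves at most $k$ tuples of a sequence. In both cases, Lemmas 14, 16 and 19 give 2 and 4. Finally, $4\Rightarrow3$ is immediate, and $2\Rightarrow1$ follows from Theorem 24. ∎

## 5 Outlook

**Unbounded Arity.** We do not know whether Theorem 20 holds for infinite signatures of unbounded arity. Our rank only measures tuples of bounded length. Some restriction on the setting is necessary, since the number of labels matters in general concrete categories [8].

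**Constants Instead of Labels.** The proof of Lemma 8 colours sets of unbounded size. We do not know whether a hereditary class must be labelled-wqo if it is wqo with any fixed number of named elements.

**Effective Bounds.** Lemmas 14 and 16 rely on compactness and give no numerical bounds. We have also made no attempt to optimise the algorithm of Theorem 23.

## A Proofs of Section 2

### Proof of Lemma 5

For $1\le j<k$, consider the matrix with rows $S'^j$, columns $T'^{k-j}$ and entries $\mathrm{qf}(\bar u\bar w)$. The rank $\rho(S',T')$ is the total number of distinct rows and distinct columns of these matrices.

Passing to a submatrix increases neither number. Deleting duplicate rows or columns changes neither number, and deleting duplicate columns preserves which rows are equal. Conversely, if a submatrix has the same finite numbers, then it meets every class of rows and every class of columns. This proves 1 and 2.

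For 3, choose one tuple in each class. For the converse, the entries range over a finite set, so a bound on the number of distinct rows bounds the number of distinct columns. ∎

## B Proofs of Section 3

### Proof of Lemma 8

**Naming elements.** Let $\mathcal C_n$ be the class of pairs $(A,\bar a)$ with $A\in\mathcal C$ and $\bar a\in A^n$, ordered by embeddings that preserve the tuple. We claim that it is wqo.

Given an infinite sequence, we may assume that all its tuples have the same equality pattern. Colour their entries black and all other elements white. We obtain an infinite chain of colour-preserving embeddings. Each composite of these maps permutes the named elements. Two of the composites starting at the first term induce the same permutation, so the map between their targets induces the identity. This proves the claim.

Like every wqo, $\mathcal C_n$ is a finite union of upward directed subsets $U_1,\dots,U_m$. For $(B,\bar b)\in\mathcal C_n$, let $\theta_{B,\bar b}(\bar x)$ be the existential formula saying that $B$ has an embedding sending $\bar b$ to $\bar x$.

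**Existentially closed structures.** Let $\mathcal K$ consist of the structures, finite or infinite, whose finite substructures all lie in ${\downarrow}\mathcal C$. This class is universally axiomatised, so each of its members embeds in an existentially closed member. Let $M$ be existentially closed in $\mathcal K$. For $\bar a\in M^n$, let $\mathcal A(\bar a)$ be the class of finite structures with an $n$-tuple that embed in $(M,\bar a)$. It is directed, so it is contained in some ${\downarrow}U_i$.

Whenever $\mathcal A(\bar a)\subseteq{\downarrow}U_i$, equality holds. To see this, take $(B,\bar b)\in U_i$. By directedness, any finite part of the diagram of $(M,\bar a)$ is satisfied together with $\theta_{B,\bar b}(\bar a)$ in a member of $U_i$. By compactness, $\theta_{B,\bar b}(\bar a)$ holds in an extension of $M$ in $\mathcal K$, and hence in $M$.

Thus $\mathcal A(\bar a)$ is a maximal class ${\downarrow}U_i$ among ${\downarrow}U_1,\dots,{\downarrow}U_m$. By directedness, some $(B,\bar b)\in U_i$ lies in no ${\downarrow}U_j$ different from ${\downarrow}U_i$. Then $\theta_{B,\bar b}$ defines in $M$ exactly the tuples $\bar a'$ with $\mathcal A(\bar a')=\mathcal A(\bar a)$.

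Suppose that $\mathcal A(\bar a)=\mathcal A(\bar a')$, and let $c\in M$. Let $\theta$ be the formula just found for $\bar ac$. The existential formula $\exists y\,\theta(\bar x,y)$ holds of $\bar a$, so it holds of $\bar a'$. This gives $c'$ with $\mathcal A(\bar ac)=\mathcal A(\bar a'c')$. By back-and-forth, $\bar a$ and $\bar a'$ have the same complete type.

Consequently, the theory of $M$ has finitely many $n$-types, and each is isolated by a formula $\theta_{B,\bar b}$ with $B\in\mathcal C$.

**Conclusion.** The case $n=0$ shows that ${\downarrow}\mathcal C$ is the union of the ages of finitely many such structures $M$. The finite ones contribute finitely many isomorphism types. Replace each infinite one by an elementary extension $\mathfrak M$ that is a limit structure. It has the same age.

Let $X_1,X_2,\dots$ be finite subsets of $\mathfrak M$, enumerated by tuples $\bar a_i$. Choose $(B_i,\bar b_i)$, with $B_i\in\mathcal C$, whose formula isolates $\mathrm{tp}(\bar a_i)$. Colour $\bar b_i$ black and the rest of $B_i$ white. There is a colour-preserving embedding $B_i\to B_j$ with $i<j$. Compose it with an embedding $B_j\to\mathfrak M$ that sends $\bar b_j$ to $\bar a_j$. The image of $\bar b_i$ lies in $X_j$ and satisfies $\theta_{B_i,\bar b_i}$, so it has the type of $\bar a_i$. ∎

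### Proof of Lemma 9

Write $I=(a_s)$ and $J=(e_t)$, and suppose that $c$ is a counterexample. For a finite index set $S$, let $a_S$ be the increasing concatenation of the $a_s$ with $s\in S$. Define $e_T$ likewise.

**Step 1: a grid.** Choose index sets $S_0,T_0$ of the same finite size $h$ such that $cBe_{T_0}$ breaks $(a_s)_{s\in S_0}$ and $cBDa_{S_0}$ breaks $(e_t)_{t\in T_0}$. In this proof, $S$ and $T$ range over index sets of size $h$.

Since $I$ is indiscernible over $BJ$, there are tuples $D_S$ such that $a_SD_S$ has the type of $a_{S_0}D$ over $BJ$. Put $p_S=a_SD_SB$ and $q_T=e_TB$. The sequence $J$ is indiscernible over $p_S$, so $\mathrm{tp}(p_Sq_T)$ is independent of $S$ and $T$. We can therefore choose conjugates $c_{S,T}$ of $c$ such that:

- **(G1)** $\mathrm{tp}(c_{S,T},p_S,q_T)$ is independent of $S,T$, and the tuples $p_S,q_T$ contain $a_S,e_T$ respectively, in fixed positions.
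- **(G2)** $\mathrm{tp}(c_{S,T},a_S^0,q_T)\ne\mathrm{tp}(c_{S,T},a_S^1,q_T)$ and $\mathrm{tp}(c_{S,T},e_T^0,p_S)\ne\mathrm{tp}(c_{S,T},e_T^1,p_S)$.

Here $a_S^0,a_S^1$ are two increasing subsequences of $(a_s)_{s\in S}$ of the same length, in fixed positions, and similarly for $e_T^0,e_T^1$.

A *term* is a formal expression naming some $c_{S,T}$ or an entry of some $a_s,e_t,p_S,q_T$. Distinct terms may have the same value. A term has *row* indices ($s$ or $S$), *column* indices ($t$ or $T$), or both. The *shape* of a tuple of terms records the kind and coordinate of each term, the order type of all row indices, and the order type of all column indices. By the product Ramsey theorem and compactness, we may assume that rows and columns are both indexed by $\mathbb Q$ and that:

- **(G3)** the type of a tuple of terms depends only on its shape.

These three conditions are symmetric in rows and columns. They imply:

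- **(G4)** $c_{S,T}\ne c_{S',T'}$ whenever $\max S<\min S'$.

Indeed, (G3) gives $\mathrm{tp}(c_{S',T'},a^0_S,q_T)=\mathrm{tp}(c_{S',T'},a^1_S,q_T)$, whereas (G2) says that this fails for $c_{S,T}$.

Let $L$ bound the lengths of the tuples in (G2). For the rest of this proof, ranks are computed with $k=L$ in the signature that has one relation for each complete type of $L$-tuples. Elementary maps preserve these ranks.

**Step 2: a cut of small rank has a majority side.** A *box* of size $\ell$ is a pair $(U,V)$ of index sets of size $\ell$. Let $\Omega(U,V)$ be the set of values of the terms with rows in $U$ and columns in $V$. Given a partition $(Y,Z)$ of a set containing $\Omega(U,V)$, call a sub-box *left* if all its elements $c_{S,T}$ lie in $Y$, and *right* if they all lie in $Z$. By the product Ramsey theorem, a large box has a large sub-box that is left or right.

*Claim. For every $r$ there is $\ell(r)\ge h$ such that, if $\rho(Y,Z)\le r$, the box $(U,V)$ does not have both a left and a right sub-box of size $\ell(r)$.*

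Suppose that $(U_1,V_1)$ is left and $(U_2,V_2)$ is right, both being large. Apply Ramsey's theorem to $(U_1,V_2)$. We obtain a large left box and a large right box that have the same rows or the same columns. By symmetry, assume that they have the same rows $U'$. Fix $T,T'$ such that $c_{S,T}\in Y$ and $c_{S,T'}\in Z$ for all $S\subseteq U'$.

Shrink $U'$ so that each coordinate of $a_s$ lies on the same side for all $s\in U'$. Write $x^Y$ and $x^Z$ for the parts of a tuple $x$ on the two sides. Let $\bar s$ range over increasing tuples of $U'$ with as many indices as $a_S^0$. By Ramsey's theorem, shrink $U'$ again so that neither of the following depends on $\bar s$:

- the class of $(a_{\bar s}^Z,q_T^Z)$ over $Y$;
- the class of $(a_{\bar s}^Y,q_{T'}^Y)$ over $Z$.

Each of these colourings has at most $r$ colours, so for $\ell(r)$ large enough we can still choose $S\subseteq U'$. Put $a^i=a_S^i$. Then
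$$
\begin{aligned}
\mathrm{tp}(c_{S,T},a^{0,Y},a^{0,Z},q_T)&=\mathrm{tp}(c_{S,T},a^{0,Y},a^{1,Z},q_T)\\
&=\mathrm{tp}(c_{S,T'},a^{0,Y},a^{1,Z},q_{T'})\\
&=\mathrm{tp}(c_{S,T'},a^{1,Y},a^{1,Z},q_{T'})\\
&=\mathrm{tp}(c_{S,T},a^{1,Y},a^{1,Z},q_T).
\end{aligned}
$$
The first and third equalities are substitutions, and the other two follow from (G1). This contradicts (G2) and proves the claim.

**Step 3: two squares and a strip.** There are finitely many shapes of tuples of length less than $L$. By (G3), there is therefore $r$ such that $\rho(Y,Z)\le r$ whenever $Y$ and $Z$ are given by terms, with all indices used for $Y$ smaller than all indices used for $Z$. Choose $K$ so that every box of size $K-1$ has, for every partition, a left or right sub-box of size $\ell(r)$.

Let $N\ge K$ be a constant to be chosen below. Fix sets $P^-<P^+$ of $N$ rationals each, called the *anchors*. Let $P_n$ consist of the anchors and $n$ rationals between them. A *window* is a set of $K$ consecutive points of $P_n$. The *terms of $X_n$* are those whose indices all lie in one anchor or in one window, and $X_n$ is the set of their values. Every $X_n$ contains
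$$F=\Omega(P^-,P^-)\cup\Omega(P^+,P^+).$$
We record two properties of $X_n$.

**(A)** *No partition of $X_n$ of rank at most $r$ has both a left box of size $\ell(r)$ in $P^-$ and a right one in $P^+$.*

By the claim, each anchor and each window has a well-defined side, namely that of its left or right sub-boxes of size $\ell(r)$. Two such sets that share $K-1$ points have the same side. So the side is constant along the strip, which proves (A).

Next, let $x\in P_n$ run from $\max P^-$ to the $K$-th point of $P^+$. Let $Y_x$ be the set of values of the terms of $X_n$ whose indices are all at most $x$.

**(B)** *The first $Y_x$ is contained in $F$, and the last contains $X_n\setminus F$. There are $w,\beta$, independent of $N$ and $n$, such that each $Y_x$ has rank at most $w$ in $X_n$, and consecutive sets $Y_x$ differ in at most $\beta$ elements.*

The first sentence is immediate. Let $W$ be the window that ends at $x$. Elements added at step $x$ lie in $\Omega(W,W)$, which gives $\beta$. Elements of $Y_x$ have terms whose indices lie in or below $W$. The other elements of $X_n$ have terms whose indices lie in or above $W$. By (G3), the class of a tuple on either side is determined by its shape and by the positions of those of its indices that lie in $W$. This gives $w$.

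Choose $N'\ge\ell(r)$ so that every box of size $N'$ has, for every partition, a left or right sub-box of size $(\beta+1)\ell(w)$. Finally, choose $N$ so that every $2$-colouring of the pairs $(S,T)$ of an anchor is constant on some box of size $N'$.

**Step 4: an embedding fixes part of each anchor.** Since $\mathfrak M$ is Noetherian, there are $n_1<n_2<\cdots$ and elementary maps $f_{ij}\colon X_{n_i}\to X_{n_j}$ with $f_{jl}f_{ij}=f_{il}$. By Ramsey's theorem, we may assume that they all induce the same partial map $\pi$ from $F$ to $F$. If $\pi(x)=y$, then
$$f_{23}(y)=f_{13}(x)=y=f_{23}(x),$$
so $x=y$. Hence there is an elementary map $f\colon X_n\to X_{n'}$ that fixes each element of $F$ or sends it outside $F$. Moreover, $n'$ can be taken as large as we like compared with $n$.

Each anchor contains a box of size $N'$ whose elements $c_{S,T}$ are either all fixed or all sent outside $F$. We rule out the second case.

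Pull back by $f$ the partitions of $X_{n'}$ given by (B), with $f^{-1}(Y_x)$ as the left side. In the second case, the box is right for the first partition and left for the last. For each partition, it has a left or right sub-box of size $(\beta+1)\ell(w)$. Split the rows of this sub-box into $\beta+1$ consecutive blocks of size $\ell(w)$. By (G4), different blocks give disjoint sets of elements $c_{S,T}$. So in one block none of these elements changes side at the next step. By the claim, the side of the box is the same for consecutive partitions, a contradiction.

Thus each anchor has a box of size $N'\ge\ell(r)$ whose elements $c_{S,T}$ are fixed by $f$.

**Step 5: a gap.** Choose a term of $X_{n'}$ for each element of $f(X_n)$. For the elements $c_{S,T}$ of the two fixed boxes, choose a term of the corresponding anchor. This is consistent by (G4).

At most $2h|X_n|$ indices are used. For $n'$ large enough, some $K$ consecutive points between the anchors are unused. Each chosen term lies entirely below or entirely above these points. This partitions $f(X_n)$, with rank at most $r$. The pullback of this partition to $X_n$ has a left box of size $\ell(r)$ in $P^-$ and a right one in $P^+$, which contradicts (A). ∎

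### Proof of Lemma 10

Suppose that the lemma fails for $I$, indexed by $\mathbb R$. A minimal finite subset of the given set that breaks $I$ has at least two elements. Write it as $Bbc$. Then $I$ is indiscernible over $Bb$ and over $Bc$.

Put $I_1=I_{<0}$ and $I_2=I_{>0}$. By sliding over $Bb$, there are conjugates $c_1,c_2$ of $c$ such that $I$ is indiscernible over $Bc_i$ and $Bbc_i$ breaks $I_i$.

Apply Lemma 9 to $I_1,I_2$, with parameters $Bc_1$ and element $c_2$. One of $I_1,I_2$ is indiscernible over the other together with $Bc_1c_2$. This conclusion is symmetric in the indices $1$ and $2$, so assume that $I_2$ is indiscernible over $Bc_1c_2I_1$.

We also know that $I_1$ is indiscernible over $Bc_1I_2$. Apply Lemma 9 again, with $Bc_1$ in place of $B$, with $D=\{c_2\}$, and with element $b$. Either $I_1$ is indiscernible over $Bbc_1$, or $I_2$ is indiscernible over $Bbc_2$. Both are false. ∎

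### Proof of Lemma 11

Let $I=(a_t)_{t\in\mathbb R}$. Call $u$ a *breakpoint* of $c$ if $I_{<u}$ is indiscernible over $cI_{\ge u}$ and $I_{>u}$ is indiscernible over $cI_{\le u}$.

**Breakpoints exist.** By Lemma 9 with $B=a_u$, every $u$ satisfies at least one of these two conditions. The first defines a closed initial segment of $\mathbb R$, and the second a closed final segment, because indiscernibility is checked on finite sets. If $c$ breaks $I$, neither segment is all of $\mathbb R$. They are then both non-empty, and they meet since $\mathbb R$ is connected.

By sliding, it suffices to show that the elements with breakpoint $0$ have finitely many types over $I$. For such an element $c$, the type of $(c,a_{t_1},\dots,a_{t_n})$ depends only on the order type of $(0,t_1,\dots,t_n)$. So its type over $I$ is determined by the types
$$\tau_n(c)=\mathrm{tp}(c,a_{-n},a_{-n+1},\dots,a_n),\qquad n\in\mathbb N.$$

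**A convergent sequence.** Suppose that there are infinitely many such types. By König's lemma and saturation, there are elements $c_\infty,c_1,c_2,\dots$ with breakpoint $0$, with pairwise distinct types over $I$, and with $\tau_i(c_i)=\tau_i(c_\infty)$ for all $i$. For each $i$, we can then choose $n_i\ge2$ such that
$$\tau_{n_i}(c_i)\ne\tau_{n_i}(c_j)\quad\text{for all } j\ne i.$$

Let $X_i$ consist of $c_i$ and the entries of $a_{-m_i},a_{-m_i+1},\dots,a_{m_i}$, where $m_i$ is chosen below. Let $X_\infty$ consist of $c_\infty$ and all entries of $I$.

Some infinite subsequence of $(X_i)$ is increasing under elementary maps. Every subset of $X_j$ of size at most $j$ maps elementarily into $X_\infty$, because its indices can be moved into $[-j,j]$ and $\tau_j(c_j)=\tau_j(c_\infty)$. Hence, for infinitely many $i$, there is an elementary map $f_i\colon X_i\to X_\infty$.

**Finitely many patterns.** Give each element of $X_\infty$ one name: either $c_\infty$, or a coordinate of some $a_t$. The *pattern* of a tuple of $X_\infty$ records the coordinates in the names and the order type of their indices together with $0$. The pattern determines the type.

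Colour each pair $s<s'$ in $\{1,\dots,m_i\}$ by the pattern of
$$f_i(c_i,a_{-s'},a_{-s},a_0,a_s,a_{s'}).$$
The finite set of colours does not depend on $i$. So we may choose $m_i$ in advance to guarantee a homogeneous set $H_i$ of size $n_i$.

For $H\subseteq H_i$ with $|H|\ge2$, the pattern of $f_i(c_i,a_0,(a_{-s},a_s)_{s\in H})$ is determined by $|H|$ and the colour of $H_i$, since an order type is determined by pairs. Up to a fixed rearrangement, the type of this tuple is $\tau_{|H|}(c_i)$.

Two of the sets, $H_i$ and $H_j$ with $i\ne j$ and $n_i\le n_j$, have the same colour. Then $\tau_{n_i}(c_i)=\tau_{n_i}(c_j)$, a contradiction. ∎

### Proof of Lemma 13

If $I$ is constant, take $Z_u=E$. Otherwise, let $Z^0_u$ be the set of elements that break $I_{>u}$, and let $Y^0_u$ be its complement. The set $Y_u^0$ increases with $u$ and contains the entries of $a_t$ for $t\le u$. The set $Z_u^0$ contains the non-constant entries of $a_t$ for $t>u$. By (T2), $I_{>u}$ is indiscernible over $Y_u^0$.

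**The rank is finite.** Suppose that $\rho(Y^0_u,Z^0_u)$ is infinite. Then $Y_u^0$ has short tuples $\bar y_1,\bar y_2,\dots$ of the same length that are pairwise inequivalent over $Z_u^0$. Let $n$ be given by (T3) for $I_{>u}$, and fix a set $H\subseteq(u,\infty)$ of size $kn$.

For $i<j$, some short tuple $\bar z$ of $Z_u^0$ satisfies $\mathrm{qf}(\bar y_i\bar z)\ne\mathrm{qf}(\bar y_j\bar z)$. By sliding over $\bar y_i\bar y_j$, we may assume that every entry of $\bar z$ breaks $(a_t)_{t\in H}$. The existence of such a $\bar z$ is expressed by one formula $\varphi(\bar y_i,\bar y_j)$ with parameters $a_H$.

Extract from $(\bar y_i)$ a sequence $J$ indiscernible over $I_{>u}$. Then $I_{>u}$ is indiscernible over $J$, and increasing pairs of $J$ satisfy $\varphi$. A witness $\bar z$ for one such pair breaks $J$. By (T2), one of its entries breaks $J$. That entry also breaks $I_{>u}$, which contradicts (T1).

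**The cuts are linked.** Let $u\le v$, and choose a finite set $B$ that represents $Y_u^0$ over $Z_u^0$. Take a short tuple $\bar z$ of $Z_u^0$. Its entries break $I_{>u}$ on finitely many indices. Sliding over $B$ moves these indices above $v$, and moves $\bar z$ to a tuple of $Z_v^0$. The two tuples are equivalent over $B$, and hence over $Y_u^0$ by Lemma 5(2). So $Z_v^0$ represents $Z_u^0$ over $Y_u^0$.

Put $Y_u=Y_u^0\setminus E$ and $Z_u=Z_u^0\cup E$. Items 1 and 2 hold. Adding $E$ to a finite set that represents $Z_u^0$ over $Y_u^0$ gives a finite set that represents $Z_u$ over $Y_u$. So $\rho(Y_u,Z_u)$ is finite. It does not depend on $u$, since translations of $\mathbb R$ are induced by automorphisms that fix $E$.

By substitution, $Z_v$ represents $Z_u$ over $Y_u$. Hence $\rho(Y_u,Z_v)=\rho(Y_u,Z_u)$, which gives item 3. ∎

### Proof of Lemma 14

We first show that there is $N$ with the following property: every set $W\subseteq\mathfrak M$ of size $N$ admits a partition $(Y,Z)$ of $\mathfrak M$, of some finite rank $r$, such that
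$$|W\cap Y|>kr\quad\text{and}\quad|W\cap Z|>kr.$$
Otherwise, extract from larger and larger counterexamples an indiscernible sequence of distinct elements. Lemma 13 gives a partition of finite rank $r$ with infinitely many of these elements on each side. Take $kr+1$ of them from each side. An automorphism sends them into a counterexample, a contradiction.

The rest follows the usual construction of a decomposition from balanced separations, as in [11]. Let $A\subseteq\mathfrak M$ be finite. We recursively split sets $X\subseteq A$, each equipped with a set $W$ of size at most $N$ that represents $A\setminus X$ over $X$. We start from $X=A$ and $W=\emptyset$, and stop when $|X|\le1$.

If $|W|<N$, pick $x\in X$ and split $X$ into $\{x\}$ and $X\setminus\{x\}$. Equip the latter with $W\cup\{x\}$.

If $|W|=N$, take $(Y,Z)$ as above and split $X$ into $X\cap Y$ and $X\cap Z$. Let $W_Z$ represent $A\cap Z$ over $A\cap Y$, with $|W_Z|\le kr$. Then $(W\cap Y)\cup W_Z$ has size less than $N$.

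This set represents $A\setminus(X\cap Y)$ over $X\cap Y$. Indeed, given a tuple, first replace its part outside $X$ by a tuple of $W$ equivalent over $X$. Then replace the part of the result that lies in $Z$ by a tuple of $W_Z$ equivalent over $A\cap Y$. The set $X\cap Z$ is treated symmetrically.

The pair $(|X|,|W|)$ decreases lexicographically, so the recursion ends. By Lemma 5(3), all the sets obtained have rank bounded in terms of $N$ and $\sigma$. ∎

### Proof of Lemma 16

Suppose that there are arbitrarily long bad $r$-chains $(X_i)$ in finite subsets $A$ of $\mathfrak M$. For each $i$, choose tuples $s_i,t_i$ of length $kr$, with repetitions if needed, such that $s_i$ represents $X_i$ over $A\setminus X_i$ and $t_i$ represents $A\setminus X_i$ over $X_i$.

Extract an indiscernible sequence $I$ from the sequences $(s_it_i)$. Let $E$ be the set of constant entries in the second half of its tuples. Lemma 13 gives partitions $(Y_u,Z_u)$ of some rank $r'$. Put $n=2r'+2$.

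Subchains of bad chains are bad. So, after applying an automorphism, we have a bad chain $X_1,\dots,X_n$ in some $A$ whose tuples $s_it_i$ are the members of $I$ with indices $1,\dots,n$. Since $s_i$ is disjoint from $t_i\supseteq E$, we get
$$s_i\subseteq Y_u\ \text{ for } i\le u,\qquad t_i\subseteq Z_u\ \text{ for } i>u.$$

Colour the short tuples of $Y_n$ by their classes over $Z_n$, and those of $Z_1$ by their classes over $Y_1$. Each colouring has at most $r'$ colours. By Lemma 13(3) and Lemma 5, for $1\le u\le n$:

- tuples of $Y_u$ with the same colour are equivalent over $Z_u$;
- tuples of $Z_u$ with the same colour are equivalent over $Y_u$.

The set of colours occurring in $X_i\cap Y_i$ increases with $i$, and the set occurring in $(A\setminus X_i)\cap Z_i$ decreases. Hence both are unchanged from some $u$ to $v=u+1$. We show that
$$Y=X_u\cup(X_v\cap Y_u)$$
is tight for $(X_u,A\setminus X_v)$, which contradicts badness.

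For a short tuple $\bar y$ of $Y$, obtain $\bar y^*$ by replacing its part in $X_u$ with a tuple of $s_u$ equivalent over $A\setminus X_u$. Then $\bar y^*$ lies in $X_v\cap Y_u$ and is equivalent to $\bar y$ over $A\setminus Y$.

For a short tuple $\bar z$ of $A\setminus Y$, obtain $\bar z^*$ by replacing its part outside $X_v$ with a tuple of $t_v$ equivalent over $X_v$. Then $\bar z^*$ lies in $(A\setminus X_u)\cap Z_u$, hence outside $Y$, and is equivalent to $\bar z$ over $Y$.

By the choice of $u$, some tuple $\bar y'$ of $X_u\cap Y_u$ has the colour of $\bar y^*$. For every $\bar z$ of complementary length,
$$\mathrm{qf}(\bar y\bar z)=\mathrm{qf}(\bar y^*\bar z)=\mathrm{qf}(\bar y^*\bar z^*)=\mathrm{qf}(\bar y'\bar z^*)=\mathrm{qf}(\bar y'\bar z).$$
So $X_u$ represents $Y$ over $A\setminus Y$. Symmetrically, using a tuple of $(A\setminus X_v)\cap Z_v$ with the colour of $\bar z^*$, the set $A\setminus X_v$ represents $A\setminus Y$ over $Y$. Lemma 5(1) shows that $Y$ is tight. ∎

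### Proof of Lemma 17

**Uncrossing.** Let $Y$ be tight for $(S,T)$. We claim:

- **(U1)** If $H\cap T=\emptyset$, then $\rho(H\cap Y)\le\rho(H)$. If these ranks are equal and positive, then $Y\cup H$ is tight.
- **(U2)** If $H\cap S=\emptyset$, then $\rho(H\setminus Y)\le\rho(H)$. If these ranks are equal and positive, then $Y\setminus H$ is tight.

Statement (U2) is (U1) for the complement of $Y$, with $S$ and $T$ exchanged.

To prove (U1), assume that $P=H\cap Y$ is non-empty, and put $Q=(Y\setminus H)\cup T$. Since $T$ represents $A\setminus Y$ over $Y$, the set $Q$ represents $A\setminus P$ over $P$. Also $P\subseteq H$ and $Q\subseteq A\setminus H$. Therefore
$$\rho(P)=\rho(P,Q)\le\rho(H).$$

If equality holds, then $P$ represents $H$ over $A\setminus H$. Given a short tuple $\bar x$ of $Y\cup H$, replace its part in $H$ by an equivalent tuple of $P$. The result $\bar x'$ lies in $Y$ and is equivalent to $\bar x$ over $A\setminus(Y\cup H)$. This has two consequences.

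First, $S$ represents $Y\cup H$ over its complement, because $S$ represents $Y$ over $A\setminus Y$. Second, let $\bar z$ lie outside $Y\cup H$, and let $\bar z'$ in $T$ be equivalent to it over $Y$. Then
$$\mathrm{qf}(\bar x\bar z)=\mathrm{qf}(\bar x'\bar z)=\mathrm{qf}(\bar x'\bar z')=\mathrm{qf}(\bar x\bar z'),$$
so $T$ represents the complement of $Y\cup H$ over $Y\cup H$. Thus $Y\cup H$ is tight.

**A minimal decomposition.** We use the exchange argument of [6]. Let $v_q$ count the nodes of rank at least $q$, and let $e_q$ count the parent–child pairs of such nodes. Among the decompositions of width at most $r$, empty sets being allowed, choose $\mathcal T$ for which
$$(v_r,e_r,v_{r-1},e_{r-1},\dots,v_1,e_1)$$
is lexicographically least.

Let $t'$ be an ancestor of $t$ such that $S=X_t$ and $T=A\setminus X_{t'}$ are non-empty and $(S,T)$ has a tight set. Put $p=\rho(S,T)$. Every node on the path from $t'$ to $t$ has rank at least $p$. Suppose for a contradiction that all of them have rank greater than $p$. In particular, $t\ne t'$.

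A *side node* is a descendant of $t'$ that is incomparable with $t$. Choose a tight set $Y$ that splits as few sets of side nodes as possible, where $Y$ *splits* $H$ if both $H\cap Y$ and $H\setminus Y$ are non-empty.

Form $\mathcal T'$ by replacing the subtree rooted at $t$ with a fresh copy of the subtree rooted at $t'$. The root of this copy, called the *junction*, counts both as the old $t$ and as the fresh $t'$. Assign sets as follows:

- the fresh copy of a node $u$ carries $X_u\cap Y$;
- an old node $u$ on the path carries $X_u\cup Y$;
- an old side node $u$ carries $X_u\setminus Y$;
- all other old nodes keep their sets.

This is a decomposition, and the junction carries $Y$, of rank $p$.

Each node $u$ of $\mathcal T$ has one or two copies in $\mathcal T'$. We claim that *each copy has rank at most $\rho(X_u)$, and that if one copy has rank $\rho(X_u)>p$, then any other copy has rank at most $p$.*

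- A node with only one copy keeps its set.
- For a node on the path, apply (U1) to $X_u$ and (U2) to $A\setminus X_u$. If one copy keeps the rank, the other carries a tight set.
- For a side node, apply (U1) and (U2) to $H=X_u$. If a copy keeps a positive rank, then $Y\cup H$ or $Y\setminus H$ is tight. If $Y$ split $H$, this new tight set would split fewer sets of side nodes, as these sets are pairwise nested or disjoint. So $Y$ does not split $H$, and the other copy is empty.

Now compare $\mathcal T'$ with $\mathcal T$ for $q=r,r-1,\dots,p+1$. By the claim, sending a copy to its original is injective on the nodes of rank at least $q$. It maps them to nodes of rank at least $q$, and it preserves parent–child pairs, since the junction is not among them. So neither $v_q$ nor $e_q$ increases. By minimality, all of these numbers are unchanged.

For $q=p+1$, this map is then an isomorphism between the forests induced by the nodes of rank greater than $p$. In $\mathcal T$, the nodes $t$ and $t'$ are connected in this forest. Their preimages are the fresh $t$ and the old $t'$, which are separated by the junction. This is a contradiction.

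Finally, delete the empty nodes and contract the nodes that are left with one child. The family of non-empty sets does not change, so the property just proved is preserved. ∎

### Proof of Lemma 19

We ignore the empty structure and assume that $r\ge1$. For each $A\in\mathcal D$, fix a decomposition given by Lemma 17, and order $A$ by the left-to-right order of the leaves.

**Levels.** Let $t$ have rank $p$. The *run* of $t$ consists of its ancestors $t'$ of rank $p$, including $t$ itself, such that no node between $t'$ and $t$ has smaller rank. List it from the top as $t_1,\dots,t_m=t$. Call a pair $(t_i,t_{i+1})$ *linked* if
$$\rho(X_{t_{i+1}},A\setminus X_{t_i})=p.$$
Let $d(t)$ be the number of these pairs that are not linked. The root is the only node of rank $0$, and it has $d=0$.

The numbers $d(t)$ are bounded. To see this, take $t_1$ and the lower node of each unlinked pair. Any two of their sets $X\subseteq X'$ satisfy $\rho(X,A\setminus X')<p$, by monotonicity of the rank. A tight set for $(X,A\setminus X')$ would give, by Lemma 17, a node of rank less than $p$ between them. So these $d(t)+1$ sets form a bad $r$-chain.

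Put $\lambda(t)=(\rho(X_t),d(t))$, ordered lexicographically. This function has finite range.

**Numbering tuples.** Let $t^*$ be the highest node in the run of $t$ with $d(t^*)=d(t)$. Then $(t^*)^*=t^*$. At each node of the form $t^*$, number the classes of short tuples of $X_{t^*}$ over $A\setminus X_{t^*}$ with distinct elements of $\{1,\dots,r\}$. At the root, use the number $1$ for all tuples. For a short tuple $\bar x$ of $X_t$, let $\nu_t(\bar x)$ be its number at $t^*$.

All consecutive pairs of the run between $t^*$ and $t$ are linked. By Lemma 5, applied to each of them, two tuples of $X_t$ of the same length have the same number $\nu_t$ exactly when they are equivalent over $A\setminus X_t$.

**Tables.** Let $t$ have children $t_1$ and $t_2$. For a tuple $\bar x$ of $X_t$, consider the following data: which entries lie in which child, and the numbers $\nu_{t_1},\nu_{t_2}$ of the non-empty parts, when these parts are short. By substitution, these data determine

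- $\nu_t(\bar x)$, if $\bar x$ is short;
- $\mathrm{qf}(\bar x)$, if $\bar x$ has length $k$ and meets both children.

Call these two partial functions the *table* of $t$. There are finitely many possible tables.

A structure of size $n$ is determined by its tree, which has $2n-1$ nodes, by the tables, and by the one-element structures and the numbers at the leaves. This gives the bound $2^{O(n)}$.

**The well-quasi-order.** Let $\Lambda$ be a wqo. Suppose that some infinite sequence of ordered, $\Lambda$-labelled members of $\mathcal D$ has no increasing pair. Take the disjoint union of their decompositions. Write $t\preceq u$ if there is an embedding $X_t\to X_u$ that preserves the linear order, does not decrease labels, and carries $\nu_t$ to $\nu_u$. We check the hypotheses of Theorem 18.

For each $n$, the nodes with $|X_t|\le n$ are wqo, since they form a finite union of subsets of finite powers of $\Lambda$. In particular, the leaves are wqo and there is no infinite strictly decreasing sequence. The roots are not wqo, by assumption.

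Suppose that $t'$ is an ancestor of $t$ and that $\lambda(t)=\lambda(t')\le\lambda(u)$ for all $u$ between them. Then $t'$ lies in the run of $t$ and $d(t')=d(t)$. Hence $t^*=(t')^*$, and the inclusion $X_t\subseteq X_{t'}$ shows that $t\preceq t'$.

Theorem 18 now gives an infinite antichain of nodes whose left children increase and whose right children increase. Two of these nodes have the same table. The union of the embeddings between their children preserves the linear order and does not decrease labels. By the equality of tables, it also preserves the numbers and the quantifier-free types of all $k$-tuples. So the two nodes are comparable, a contradiction. ∎

## C Proofs of Section 4

### Proof of Lemma 22

Suppose that $\mathcal C$ is labelled-wqo. Then so is ${\downarrow}\mathcal C$, by Theorem 20. If minimal obstructions had unbounded size, we could choose infinitely many of strictly increasing size, with $|S|$ and $|T|$ constant. Give $S$, $T$ and the remaining elements three incomparable labels. One obstruction then embeds in a larger one, with $S$ and $T$ mapped onto their counterparts. This contradicts minimality.

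Conversely, suppose that minimal obstructions have at most $s$ elements. By Lemma 19, it suffices to show that long $r$-chains in a structure $A\in{\downarrow}\mathcal C$ are not bad. By Ramsey's theorem, a long chain has a subchain $X_0\subseteq\dots\subseteq X_{s+1}$ such that $\rho(X_i,A\setminus X_j)$ has the same value $p$ for all $i<j$.

Choose $S$ representing $X_0$ over its complement, and $T$ representing $A\setminus X_{s+1}$ over its complement, both of size at most $kr$. Then $\rho(S,T)=p$. Put
$$A'=S\cup T\cup(X_{s+1}\setminus X_0).$$

If $(A',S,T)$ were an obstruction, it would contain a minimal one $(B,S,T)$. Since $|B|\le s$, the set $B$ misses some $X_{i+1}\setminus X_i$. The rank of $B\cap X_i$ in $B$ is then at most $\rho(X_i,A\setminus X_{i+1})=p$. So $B\cap X_i$ is tight for $(S,T)$ in $B$, a contradiction.

Hence $(S,T)$ has a tight set $Y'$ in $A'$. Put $Y=Y'\cup X_0$. By substitution, $Y'$ represents $Y$ over $A\setminus Y$, and $A'\setminus Y'$ represents $A\setminus Y$ over $Y$. Therefore $\rho(Y)=p$ in $A$. So $Y$ is tight for $(X_0,A\setminus X_{s+1})$, and the chain is not bad. ∎
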